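\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathbf M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{\bf On fractal singularities in a variational model of charged drops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sharp points on the surface of an electrified liquid are traditionally described by Taylor cones. It has been asked whether these cones also describe the singularities of energy minimizers in the Debye--H\"uckel-type model of charged drops due to Muratov and Novaga. We show that for a large dielectric constant $\eps$ the answer is negative and the singular set is fractal. Given any positive charge and any $d<3/2$, if $\eps$ is large enough then minimizers exist in the whole of $\R^3$, their diameter is of order $\eps^{1/6}$, and the singular set of every minimizer has Hausdorff dimension at least $d$. In view of the known partial regularity, this dimension is not an integer. Moreover, no Taylor cone arises as a blow-up. The mechanism is an infinite cascade of branching liquid filaments that carry the electric flux away from the bulk of the drop.
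\end{abstract}

\section{Introduction}

A liquid surface in a strong electric field tends to form sharp points. Taylor explained this by exhibiting a conducting cone on which capillary and electric stresses balance \cite{taylor64}, and his construction underlies much of the theory of electrosprays \cite{mora07}. For a dielectric liquid, conical equilibria exist when the dielectric constant exceeds a value close to $17.6$. There are then two admissible angles, one tending to Taylor's angle and the other to zero as the dielectric constant grows \cite{li94,ramos94,stone99}.

Relating these special solutions to energy minimization has proved difficult. The energy of a perfectly conducting drop, which goes back to Rayleigh \cite{rayleigh}, has no minimizers \cite{goldman15}. Muratov and Novaga \cite{mn16} showed that an arbitrarily small smooth protrusion lowers the energy of a charged ball, and they restored existence by accounting for the entropy of the free ions. In suitable units their energy is
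\begin{align}\label{eq:F}
\mathcal F=P(\Omega)+\int_{\R^3}a_\Omega|\nabla v|^2\,dx+K\int_\Omega\rho^2\,dx,
\qquad a_\Omega=1+(\eps-1)\chi_\Omega .
\end{align}
Here $\Omega\subset\R^3$ is the drop, $P$ is the De Giorgi perimeter, $\eps>1$ is the dielectric constant, and $K>0$ measures the entropic effect. The potential $v\in D^1(\R^3)$ and the free charge density $\rho\in L^2(\R^3)$ are related by $-\dv(a_\Omega\nabla v)=\rho$. The constraints are
\begin{align}\label{eq:A}
|\Omega|=V:=|B_1|,\qquad \Omega\subset B_R,\qquad \rho=0\ \text{outside }\Omega,\qquad \int\rho\,dx=Q .
\end{align}
We also allow $R=\infty$, meaning that there is no container.

The regularity and shape of the minimizers were left open in \cite{mn16}. De Philippis, Hirsch and Vescovo \cite{dhv} proved partial regularity. They asked what the structure of the singularities is, whether they agree with Taylor cones, and whether the container can be removed. Finding a rigorous setting for Taylor cones is also the first open problem in the survey \cite{gr17}. We address these questions for large $\eps$. The singularities turn out to be far from a finite collection of conical tips: they form a set whose dimension lies strictly between one and two.

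\section{Fractal singularities of the variational model with finite screening}

We take $\partial\Omega$ to be the set of points $x$ with $0<|\Omega\cap B_r(x)|<|B_r|$ for all $r>0$. The \emph{singular set} $\Sigma$ consists of the points of $\partial\Omega$ near which $\Omega$ is not, up to a null set and a rotation, the subgraph of a $C^1$ function. We write $X$ for the closed support of the measure $\chi_\Omega\,dx$. The following is known.

\begin{theorem}[\cite{mn16,dhv,mv23}]\label{t:known}
Let $Q,K>0$, $\eps>1$ and $1<R<\infty$.
\begin{enumerate}[(i)]
\item Problem \eqref{eq:F}--\eqref{eq:A} has a minimizer, and $\dim_H\Sigma<2$ for every minimizer.
\item There is $Q_0(\eps,K)>0$ such that for $Q<Q_0$ the minimizers are balls. This also holds for $R=\infty$.
\end{enumerate}
\end{theorem}

\noindent In addition, $\Sigma$ is empty when $\eps$ is close to $1$ \cite{dhv}. The dimension bound comes from higher integrability of $\nabla v$, as in the related optimal design problem \cite{ab93,lin93,fj15}. The picture based on Taylor cones suggests that it could be improved to $\dim_H\Sigma=0$. Our main result shows that this is false, however small the charge.

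\begin{theorem}\label{t:main}
Let $Q,K>0$ and $1<d<3/2$. There are $C=C(Q,K)$ and $\eps_0=\eps_0(Q,K,d)$ such that the following holds for $\eps\ge\eps_0$.
\begin{enumerate}[(i)]
\item Problem \eqref{eq:F}--\eqref{eq:A} has a minimizer for $R=\infty$.
\item If $C\eps^{1/6}\le R\le\infty$, then every minimizer is also a minimizer for $R=\infty$, and it satisfies
\[
C^{-1}\eps^{1/6}\le\operatorname{diam}X\le C\eps^{1/6},\qquad d\le\dim_H\Sigma<2 .
\]
\end{enumerate}
\end{theorem}

The exponent $3/2$ has a simple heuristic origin. Set
\[
h=\eps^{-1/2},\qquad L=h^{-1/3}=\eps^{1/6},\qquad c_0=3\pi^{1/3}.
\]
A filament of radius $b$ carrying an electric flux $m$ costs $2\pi b+h^2m^2/(\pi b^2)$ per unit length. For the best $b$ this equals $c_0(hm)^{2/3}$. Releasing the same flux into the vacuum from a region of size $r$ costs about $m^2/r$. The two costs balance over a length $r$ when $m\sim h^{1/2}r^{3/2}$, so the flux $Q$ should be shared among about $(L/r)^{3/2}$ branches of size $r$. The difficulty is to show that, for a fixed $\eps$, leakage through the smooth part of the surface never ends this cascade.

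Section \ref{s:exist} gives the basic construction and proves existence. Section \ref{s:holder} shows that $v$ is $\frac12$-H\"older continuous with constant $Ch^{1/2}$, so that sets of dimension less than $3/2$ cannot carry charge. Section \ref{s:thin} shows that branches cannot fade away, and Section \ref{s:thick} that branches with large flux are essentially one-dimensional. Section \ref{s:branch} combines these facts to construct a Cantor set of singular points.

The cost $m^{2/3}$ is that of branched transport, from which we borrow dyadic trees and the exclusion of cycles by concavity \cite{xia03,bcm09}. Branched transport was derived from a model of flux tubes in superconductors in \cite{cgos18}, and the dimension of the measure irrigated in that limit problem was studied in \cite{dgr23}. In contrast, Theorem \ref{t:main} concerns the original interface at finite $\eps$.

In what follows, $c$ and $C$ are positive constants depending only on $Q$ and $K$, unless indicated otherwise. We always assume that $h$ is small in terms of the parameters already fixed, and $o(1)$ denotes a quantity that tends to zero with $h$. The cube $U_r(x)=x+(-r,r)^3$ is said to have \emph{size} $r$. We write $U_r=U_r(0)$, and $\nu$ denotes the outer normal.

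\section{Well-posedness without confinement}\label{s:exist}

Until the end of Section \ref{s:branch} we take $R=\infty$. The displacement field $D=-a_\Omega\nabla v$ minimizes $\int|D|^2/a_\Omega$ among $L^2$ fields with divergence $\rho$. We may therefore regard $\mathcal F$ as a functional of $(\Omega,D)$, with $\rho=\dv D$:
\[
\mathcal F=E(\Omega,D)+K\int\rho^2,\qquad E(\Omega,D)=P(\Omega)+\int\frac{|D|^2}{a_\Omega}.
\]
If $U$ is a cube of side $\ell$ and $\int_Uf=\int_{\partial U}g$, solving a Neumann problem gives a field $Y$ in $U$ with
\begin{align}\label{eq:N}
\dv Y=f,\qquad Y\cdot\nu=g,\qquad \int_U|Y|^2\le C\|f\|_{L^{6/5}}^2+C\ell\int_{\partial U}g^2 .
\end{align}
The next lemma carries the same flux along a thin tree.

\begin{lemma}\label{l:tree}
Let $U$ be a cube of side $\ell$, let $0\neq g\in L^2(\partial U)$, and set $s=(h\int|g|)^{2/3}$. Let $B$ be the ball of radius $\min\{s,\ell/100\}$ concentric with $U$. There are a set $F=U\cap\bigcup_iB_{r_i}(x_i)$ and a field $J$ in $U$, vanishing outside $F$, such that $\dv J=(\int g)\chi_B/|B|$, $J\cdot\nu=g$, and
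\[
P(F)\le4\pi\sum_ir_i^2\le C\ell s,\qquad h^2\int_U|J|^2\le Cs\Big(\ell+h^2\int_{\partial U}g^2\Big).
\]
\end{lemma}

\begin{proof}
If $s\ge\ell/100$, take $F=U$ and use \eqref{eq:N}. Otherwise subdivide each face dyadically. For a dyadic square $q$ of side $\ell_q$, let $\hat q\subset U$ be the cube having $q$ as a face. Set $m_q=\int_qg$ and $s_q=(h\int_q|g|)^{2/3}$, and let $B_q$ be the ball of radius $s_q$ concentric with $\hat q$. For the six faces we put $s_q=s$ instead, so that $B_q=B$.

Discard the squares with $s_q=0$, and stop subdividing $q$ as soon as $s_q\ge\ell_q/100$. All the squares that occur then have $s_q\le\ell_q/50$. By H\"older's inequality, the sum of $\ell_qs_q$ over generation $k$ is at most $C2^{-k/3}\ell s$. Hence $\sum_q\ell_qs_q\le C\ell s$.

Let $q'$ be a child of $q$. Move a charge $m_{q'}$, spread uniformly over $B_q$, first radially onto the concentric ball of radius $s_{q'}$ and then by translation onto $B_{q'}$. The flux of this motion is a field $J_{q'}$ with
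\[
\dv J_{q'}=m_{q'}\Big(\frac{\chi_{B_q}}{|B_q|}-\frac{\chi_{B_{q'}}}{|B_{q'}|}\Big),\qquad
h^2\int|J_{q'}|^2\le\frac{Ch^2m_{q'}^2\ell_q}{s_{q'}^2}\le C\ell_qs_q .
\]
It is supported in the convex hull of $B_q\cup B_{q'}$, which is covered by $C\ell_q/s_q$ balls of radius $2s_q$.

If $q$ is a stopping square, \eqref{eq:N} gives a field in $\hat q$ with divergence $m_q\chi_{B_q}/|B_q|$, flux $g$ through $q$, and no flux through the other faces. Its squared norm is at most $C\ell_q\int_qg^2\le Cs\int_qg^2$. The cube $\hat q$ lies in a ball of radius $\ell_q$, and $\ell_q^2\le100\,\ell_qs_q$.

The support of $J_{q'}$ lies in $\hat q$, at distance between $\ell_q/5$ and $\ell_q$ from $q$, and the stopping cubes of each face are disjoint. Thus all these fields have bounded overlap, and their sum $J$ satisfies the stated bounds. The sum over $k$ generations has the required divergence and flux, except that the flux of each surviving square $q$ is deposited in $B_q$ instead of on $q$. Testing with smooth functions and letting $k\to\infty$ completes the proof.
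\end{proof}

\begin{proposition}\label{p:exist}
For small $h$ the minimum of $\mathcal F$ is attained. After a translation, every minimizer satisfies
\begin{align}\label{eq:global}
P(\Omega)-4\pi+\int\frac{|D|^2}{a_\Omega}\le Ch^{1/3},\qquad |\Omega\triangle B_1|\le Ch^{1/6},\qquad 0\le\rho\le C .
\end{align}
\end{proposition}

\begin{proof}
Suppose that $(\Omega',D')$ has energy at most $C$ and is admissible, except that its volume and charge are off by at most $\delta\le c$. Dilating it and multiplying $D'$ by a constant, we get
\begin{align}\label{eq:dil}
\inf\mathcal F\le\mathcal F(\Omega',D')+C\delta .
\end{align}

Let $\rho_0=Q\chi_{B_1}/V$, and let $D_0$ be its Coulomb field in vacuum. Apply Lemma \ref{l:tree} in $U_L$ with $g=D_0\cdot\nu$, so that $s=(hQ)^{2/3}$. Take $\Omega'=B_1\cup F$ and $D'=D_0$ outside $U_L$. In $U_L$, let $D'$ be the sum of $J$ and the radial field with divergence $\rho_0-Q\chi_{B_s}/|B_s|$, which vanishes outside $B_1$. Then
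\[
E(\Omega',D')\le4\pi+C(Ls+h^2/s+1/L)\le4\pi+Ch^{1/3},\qquad |F|\le CP(F)^{3/2}\le Ch^{1/2}.
\]
Hence $\inf\mathcal F\le4\pi+KQ^2/V+Ch^{1/3}$.

Every admissible pair has $P(\Omega)\ge4\pi$ and $\int\rho^2\ge Q^2/V$. This gives the first bound in \eqref{eq:global}. The second follows from the quantitative isoperimetric inequality $\min_x|\Omega\triangle B_1(x)|^2\le C(P(\Omega)-4\pi)$ of \cite{fmp08}. The third holds because the optimal density for a given set satisfies $0\le KQ\rho\le\mathcal F$ \cite[Section 2]{dhv}. The same bounds hold along a minimizing sequence $(\Omega_n,D_n)$ with optimally chosen fields.

Along a subsequence, $\chi_{\Omega_n}\to\chi_\Omega$ in $L^1_{loc}$, while $D_n\rightharpoonup D$ and $\rho_n\rightharpoonup\rho=\dv D$ in $L^2$, with $\rho=0$ outside $\Omega$. The lost volume $\delta=V-|\Omega|$ is at most $Ch^{1/6}$, and the lost charge is at most $C\delta$. Cutting along large spheres and using the isoperimetric inequality, we obtain $\liminf P(\Omega_n)\ge P(\Omega)+c\delta^{2/3}$. Lower semicontinuity of the other terms and \eqref{eq:dil} give $c\delta^{2/3}\le C\delta$. For small $h$ this forces $\delta=0$.
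\end{proof}

From now on $(\Omega,D)$ is a minimizer satisfying \eqref{eq:global}, and
\[
W(A)=\int_A\frac{|D|^2}{a_\Omega},\qquad e(A)=P(\Omega;A)+W(A).
\]

\begin{lemma}\label{l:comp}
For every set $\Omega'$ of finite volume and every $D'\in L^2$ with $\dv D'=\rho$,
\begin{align}\label{eq:comp}
E(\Omega,D)\le E(\Omega',D')+C\min\{1,|\Omega\triangle\Omega'|\}^{5/6}.
\end{align}
Furthermore, for every $x$ and almost every $r$, the cube $U=U_r(x)$ has the following property if $e(U)\le h^{1/4}$. Let $g$ be $D\cdot\nu$ minus its mean on $\partial U$. If $F\subset U$ and $J$ is divergence free in $U$ with $J\cdot\nu=g$, then
\begin{align}\label{eq:cut}
(1-o(1))\,e(U)\le P(F)+\int_U\frac{|J|^2}{a_F}+\HH^2(\Omega\cap\partial U).
\end{align}
This remains true if $g$ is computed from any field $D_1$ on $\R^3\setminus\overline U$ with $|D_1|\le|D|$ and $\dv D_1=\rho$.
\end{lemma}

\begin{proof}
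In \eqref{eq:comp} we may assume that $E(\Omega',D')\le E(\Omega,D)\le C$ and that $\delta=|\Omega\triangle\Omega'|$ is small. Subtract from $D'$ the Coulomb field of $\rho\chi_{\Omega\setminus\Omega'}$, whose $L^2$ norm is at most $C\delta^{5/6}$ by the Sobolev inequality. The new field has divergence $\rho\chi_{\Omega'}$, and \eqref{eq:dil} gives the claim.

In \eqref{eq:cut} we may assume that the right-hand side is at most $e(U)$. Then $|\Omega\cap U|+|F|\le Ce(U)^{3/2}$ by the isoperimetric inequality. By \eqref{eq:N}, there is a field $Y$ in $U$ with divergence $\rho$, constant normal flux, and $\|Y\|_{L^2}\le C\|\rho\|_{L^{6/5}(U)}\le Ce(U)^{5/4}$. Use \eqref{eq:comp} with $\Omega'=(\Omega\setminus U)\cup F$, with $D'=J+Y$ in $U$, and with $D'=D$ or $D_1$ outside. All the errors are bounded by $Ce(U)^{5/4}=o(1)e(U)$.
\end{proof}

\section{H\"older continuity of the potential and absence of Taylor cones}\label{s:holder}

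A large potential difference could be short-circuited by adding a thin tree to the drop. This leads to the following estimate.

\begin{theorem}\label{t:holder}
For large $\eps$, the potential of every minimizer satisfies
\begin{align}\label{eq:holder}
|v(x)-v(y)|\le Ch^{1/2}|x-y|^{1/2}\qquad\text{for all }x,y\in\R^3 .
\end{align}
\end{theorem}

\begin{proof}
We first show that all balls satisfy
\begin{align}\label{eq:morrey}
W(B_r(x))\le Cr^2 .
\end{align}
With a constant depending on $\eps$, this is in \cite{dhv}. For $r\ge1$ it follows from \eqref{eq:global}. For $r\le1$, let $\nabla\phi$ be the orthogonal projection of $D$ onto gradients in $L^2(B)$, where $B=B_r(x)$. Then
\[
W(B)=h^2\int_B|\nabla\phi|^2+h^2\int_B|D-\nabla\phi|^2+(1-h^2)\int_{B\setminus\Omega}|D|^2 .
\]
Using \eqref{eq:comp} with $\Omega'=\Omega\cup B$ and $D'=\nabla\phi$ in $B$, we see that the last two terms are at most $Cr^2$. Since $\Delta\phi=\rho$ is bounded, $\nabla\phi$ differs from a harmonic field by at most $Cr$. Hence $W(B_{\tau r}(x))\le C\tau^3W(B_r(x))+Cr^2$ for $\tau<1$, and iteration gives \eqref{eq:morrey}.

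Now let $U$ be a cube of side $\ell$, and let $g$ have zero mean on $\partial U$ with $|g|\le(h/\ell)^{1/2}$. Take $F,J$ from Lemma \ref{l:tree}, and take $Y$ from \eqref{eq:N} with $f=0$. Here $s\le Ch\ell$. Applying \eqref{eq:morrey} to the balls that make up $F$, we get
\begin{align}\label{eq:small}
P(F)+W(F)+h^2\int|J|^2+\int|Y|^2\le Ch\ell^2 .
\end{align}
The field $Z=J-Y$, extended by zero, is divergence free in $\R^3$. Therefore $\int D\cdot Z/a_\Omega=-\int\nabla v\cdot Z=0$, and
\[
\int\frac{D\cdot Z}{a_{\Omega\cup F}}=(1-h^2)\int_{F\setminus\Omega}\nabla v\cdot Z .
\]
Use \eqref{eq:comp} with $(\Omega\cup F,D\pm Z)$. Its error term is at most $C|F|^{2/3}\le CP(F)$, so the last integral has absolute value at most $Ch\ell^2$. On the other hand,
\[
\int_{\partial U}gv=\int_F\nabla v\cdot J=\int_{F\setminus\Omega}\nabla v\cdot Z+\int_{F\setminus\Omega}\nabla v\cdot Y+\int_{F\cap\Omega}\nabla v\cdot J .
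\]
The last two terms are bounded by $W(F)^{1/2}(\|Y\|_{L^2}+h\|J\|_{L^2})$. Thus $|\int gv|\le Ch\ell^2$ by \eqref{eq:small}. Taking the supremum over $g$, and writing $v_U$ for the mean of $v$ on $\partial U$, we find
\[
\ell^{-2}\int_{\partial U}|v-v_U|\le C(h\ell)^{1/2}.
\]

If $U'\subset U$ has side $\ell/2$ and shares a vertex with $U$, then $\partial U\cap\partial U'$ has area $3\ell^2/4$. Hence $|v_U-v_{U'}|\le C(h\ell)^{1/2}$. Since $v$ is continuous by De Giorgi's theorem, iteration shows that its value at each vertex of $U$ is within $C(h\ell)^{1/2}$ of $v_U$. This proves \eqref{eq:holder} when $x-y$ is parallel to an axis, and hence in general.
\end{proof}

A \emph{Taylor cone} is a circular cone $\{\varphi<\vartheta\}$, where $\varphi$ is the polar angle and $0<\vartheta<\pi/2$, together with a potential $|x|^{1/2}f(\varphi)$ that solves $\dv(a\nabla v)=0$ and satisfies the stress balance
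\begin{align}\label{eq:taylor}
\cot\vartheta=\tfrac14(\eps-1)f(\vartheta)^2+(1-\eps^{-1})f'(\vartheta+)^2 .
\end{align}
These are the solutions found in \cite{li94,ramos94}.

\begin{corollary}\label{c:taylor}
For large $\eps$, no Taylor cone is a limit of rescalings $r^{-1}(\Omega-x)$, $r^{-1/2}(v(x+r\,\cdot)-v(x))$ of a minimizer.
\end{corollary}

\begin{proof}
Such a limit would satisfy \eqref{eq:holder}, and in particular $|f|\le Ch^{1/2}$. On each side of $\vartheta$ we have $(f'\sin\varphi)'=-\frac34f\sin\varphi$. Inside the cone $f$ is a multiple of the Legendre function $P_{1/2}(\cos\varphi)$, and outside it is a multiple of $P_{1/2}(-\cos\varphi)$. Recall that $P_{1/2}>0$ on $[0,1]$.

Put $b=|f(\vartheta)|$ and $b'=|f'(\vartheta+)|=\eps|f'(\vartheta-)|$. Integrating the equation over $(0,\vartheta)$ gives $b'\ge c\eps\vartheta b$. Integrating it over $(\vartheta,3\vartheta/2)$ and using \eqref{eq:holder} gives $\vartheta b'\le C(h\vartheta)^{1/2}$. Hence
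\[
b'^2\le Ch/\vartheta,\qquad b^2\le C\min\{h,h^5\vartheta^{-3}\}\le Ch^{7/3}/\vartheta .
\]
By \eqref{eq:taylor}, $\vartheta\cot\vartheta\le Ch^{1/3}$, so $\vartheta$ is close to $\pi/2$. The form of $f$ outside the cone then gives $b'\le Cb$. Together with $b'\ge c\eps b$, this forces $b=b'=0$, contradicting \eqref{eq:taylor}.
\end{proof}

\section{Non-degeneracy of the thin parts of the drop}\label{s:thin}

The expected energy of a branch of size $r$ is $hr^2$, so we set
\[
N(x,r)=\frac{e(U_r(x))}{hr^2}.
\]
We call the cube $U_r(x)$ \emph{thin} if
\[
r\le h^{-1/2},\qquad e(U_r(x))\le h^{1/4}\min\{1,r^2\},\qquad |\Omega\cap U_r(x)|\le r^3 .
\]
The relative isoperimetric inequality then gives $|\Omega\cap U_r(x)|\le Ce(U_r(x))^{3/2}$. Consequently, \emph{a cube of size $\tau r$ inside a thin cube $U_r(x)$ is thin if $N(x,r)\le\tau^2h^{-1/2}$.} Below, $\tau$ is always fixed before $h$, and we use this fact without further comment.

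To \emph{normalize} $U_r(x)$ means to replace $\Omega$, $v$, $D$, $\rho$ by $r^{-1}(\Omega-x)$, $r^{-1/2}v(x+r\,\cdot)$, $r^{1/2}D(x+r\,\cdot)$, $r^{3/2}\rho(x+r\,\cdot)$. This turns the cube into $U_1$, divides $e$ by $r^2$, and preserves $N$, \eqref{eq:cut} and \eqref{eq:holder}. For a normalized thin cube we write
\[
\eta=e(U_1)=hN\le h^{1/4},\qquad \bar\eta=\eta+h^{2/3}\eta^{1/3}.
\]
Since the original density is bounded and $hr^{3/2}\le h^{1/4}$, we have
\begin{align}\label{eq:vol}
|\Omega\cap U_1|\le C\eta^{3/2},\qquad h\int_{U_1}\rho\le Ch^{1/4}\eta^{3/2}.
\end{align}

We shall use Smirnov's theorem \cite{smirnov,ps12} in the following form. Let $T$ be a compactly supported vector measure whose divergence is a finite measure. Then
\begin{align}\label{eq:smirnov}
T=T_0+\int[\gamma]\,d\Pi(\gamma),\qquad |T|=|T_0|+\int\big|[\gamma]\big|\,d\Pi(\gamma),\qquad \dv T_0=0 .
\end{align}
Here $\Pi$ is a finite measure on oriented simple Lipschitz arcs, and $[\gamma]$ is the unit tangent times length measure on $\gamma$. The initial and final points of the arcs are distributed as $(\dv T)^+$ and $(\dv T)^-$.

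\begin{lemma}\label{l:flux}
In a normalized thin cube,
\begin{align}
e(U_{1/2})&\le C\eta^{2/3}W(U_1)^{1/3}+C\eta^2,\label{eq:PW}\\
h\int_{\Omega\cap U_{1/2}}|D|&\le C\bar\eta^{1/2}\eta .\label{eq:flux}
\end{align}
\end{lemma}

\begin{proof}
By the coarea formula and \eqref{eq:vol}, we can choose $t_0\in(3/4,1)$ so that $\int_{\partial U_{t_0}}|D|^2/a_\Omega\le CW(U_1)$ and the slice $S=\Omega\cap\partial U_{t_0}$ has area $o(1)$ and perimeter at most $C\eta$. The relative isoperimetric inequality on the faces gives $\HH^2(S)\le C\eta^2$. Hence
\begin{align}\label{eq:slice}
h\int_S|D|\le C\eta W(U_1)^{1/2},\qquad \int_{\partial U_{t_0}\setminus S}|D|^2\le CW(U_1).
\end{align}
Split $D\cdot\nu$ into its parts on $S$ and off $S$, and subtract from each part its mean over $\partial U_{t_0}$. Extend the first by Lemma \ref{l:tree} and the second by \eqref{eq:N}. Since $W(U_1)\le\eta$, inequality \eqref{eq:cut} gives \eqref{eq:PW}.

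By \eqref{eq:vol} and \eqref{eq:slice}, the divergence of $D\chi_{U_{t_0}}$ has total variation $m\le C\bar\eta^{3/2}/h$. Decompose this field as in \eqref{eq:smirnov}. Fix $y\in U_{1/2}$ and $U=U_t(y)$ with $t<1/4$. Discard $T_0$, and delete from each arc the portion between its first and last visits to $\overline U$. Keeping $D$ outside $U_{t_0}$, we obtain a field $D_1$ with $|D_1|\le|D|$ and $\dv D_1=\rho$ outside $\overline U$.

The normal trace of $D_1$ on $\partial U$ has total variation at most $m$. For almost every $t$ it is also bounded pointwise by $|D|$, as one sees by averaging over thin shells around $U$. Lemma \ref{l:tree} and \eqref{eq:cut} therefore show that $f(t)=e(U_t(y))$ satisfies
\[
f(t)\le C\bar\eta\Big(t+\int_{\partial U}\frac{|D|^2}{a_\Omega}\Big)+2\HH^2(\Omega\cap\partial U).
\]
Averaging over $(t,2t)$, we get for $t\le1/8$
\begin{align}\label{eq:rec}
f(t)\le C\bar\eta t+\frac Ct\big(\bar\eta f(2t)+|\Omega\cap U_{2t}(y)|\big).
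\end{align}

We claim that, for a large constant $\Lambda$ and all dyadic $t\in[\Lambda^4\bar\eta,1/4]$,
\[
f(t)\le\Lambda\bar\eta t,\qquad |\Omega\cap U_t(y)|\le t^3 .
\]
This holds for $t=1/4$. If it holds for $2t$, the relative isoperimetric inequality gives
\[
|\Omega\cap U_{2t}(y)|\le C(\Lambda\bar\eta t)^{3/2}\le C\Lambda^{-1/2}\bar\eta t^2\le t^3 .
\]
Then \eqref{eq:rec} gives $f(t)\le C(1+\Lambda^{-3}+\Lambda^{-1/2})\bar\eta t\le\Lambda\bar\eta t$, which proves the claim.

For the smallest such $t$, the Poincar\'e inequality yields $|\Omega\cap U_t(y)|\le C\bar\eta P(\Omega;U_t(y))$. Tiling $U_{1/2}$ with these cubes, we obtain $|\Omega\cap U_{1/2}|\le C\bar\eta\eta$. Now \eqref{eq:flux} follows from the Cauchy--Schwarz inequality.
\end{proof}

A thin cube centered at a point of $X$ will be called a \emph{cell}.

\begin{lemma}\label{l:nondeg}
Every cell satisfies $N(x,r)\ge c$. For every $M$ there is $\kappa(M)>0$ such that, for small $h$, every cell with $N(x,r)\le M$ satisfies
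\[
\osc_{U_r(x)}v\ge\kappa(M)(hr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Consider a normalized thin cube with $N\le1$, so that $\bar\eta\le2hN^{1/3}$. For $t\in(1/4,1/2)$, let $u$ be harmonic in $B_t$ and equal to $v$ on $\partial B_t$. Testing the equation for $v$ with $v-u$ gives
\[
\int_{B_t}|\nabla(v-u)|^2+(\eps-1)\int_{\Omega\cap B_t}|\nabla v|^2
=(\eps-1)\int_{\Omega\cap B_t}\nabla v\cdot\nabla u+\int_{B_t}\rho(v-u).
\]
By \eqref{eq:holder}, $|v-u|\le Ch^{1/2}$ and $|\nabla u(y)|\le Ch^{1/2}(t-|y|)^{-1/2}$. Averaging in $t$ and using \eqref{eq:vol} and \eqref{eq:flux}, we find a $t$ for which the right-hand side is at most
\[
Ch^{1/2}\Big(\int_{\Omega\cap U_{1/2}}|D|+\int_{U_1}\rho\Big)\le C(\bar\eta/h)^{1/2}\eta\le CN^{1/6}\eta .
\]
Since $u$ is harmonic and $\int|\nabla u|^2\le\eta$, it follows that $W(U_\tau)\le C(\tau^3+N^{1/6})\eta$ for all $\tau\le1$.

By \eqref{eq:PW} and Young's inequality, $e(U_{\tau/2})\le\frac1{16}e(U_\tau)+CW(U_\tau)$ whenever $U_\tau$ is thin. Iterating a fixed number $k$ of times gives
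\[
e(U_{2^{-k}})\le C(8^{-k}+N^{1/6})\eta ,
\]
with $C$ independent of $k$. We can thus fix $k$ and $N_0>0$ with the following property: if $U_r(x)$ is thin and $N(x,r)\le N_0$, then $U_{2^{-k}r}(x)$ is thin and $N(x,2^{-k}r)\le\frac12N(x,r)$. Repeating this shows that the perimeter has zero density at $x$, so $x$ is not in the reduced boundary.

If $N(x,r)\le N_0/4$, this applies to all the cubes $U_{r/2}(y)$ with $y\in U_{r/2}(x)$. Hence $P(\Omega;U_{r/2}(x))=0$. By \eqref{eq:vol}, $\Omega\cap U_{r/2}(x)$ is then a null set, and $x\notin X$. This proves the first claim.

Now normalize a cell with $N\le M$. The first claim gives $e(U_{1/8})\ge ch$. Applying \eqref{eq:PW} in $U_{1/4}$, we deduce $W(U_{1/4})\ge c_Mh$. Test the equation with $\zeta(v-v(0))$, where $\zeta$ is a cutoff between $U_{1/4}$ and $U_{1/2}$. By \eqref{eq:vol}, \eqref{eq:flux} and $\int_{U_1\setminus\Omega}|D|\le C\eta^{1/2}$,
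\[
W(U_{1/4})\le C\Big(\int_{U_{1/2}}|D|+\int_{U_1}\rho\Big)\osc_{U_1}v\le C_Mh^{1/2}\osc_{U_1}v .
\]
This proves the second claim.
\end{proof}

\section{One-dimensionality of the branches with large flux}\label{s:thick}

Fix $d\in(1,3/2)$ and put $\beta=(d-1)/4$. The \emph{core} of a cell $U_r(x)$ is the closed cube $\overline U_{r/2}(x)$, and its \emph{weight} is
\[
N(x,r)^\beta r^d=h^{-\beta}e(U_r(x))^\beta r^{1+2\beta}.
\]
A \emph{refinement} of a cell of size $r$ is a finite family of cells contained in it, of sizes at most $r/100$, whose cores cover the part of $X$ in its core, and whose total weight is at most half of its weight.

\begin{proposition}\label{p:thick}
There are $M,\tau_0>0$, depending on $Q,K,d$, such that for small $h$ every cell with $M\le N(x,r)\le h^{-1/4}$ has a refinement by cells of size at least $\tau_0r$.
\end{proposition}

The proof passes to a limit in which the drop becomes an optimal transport network. We identify $1$-currents with vector measures. A rectifiable one has the form $T=\theta\xi\HH^1$, where $\theta\ge0$ vanishes outside a countably rectifiable set and $\xi$ is a unit tangent field. The functional $\MM(T)=\int\theta^{2/3}d\HH^1$ is subadditive. We write $\|\cdot\|$ for total variation and use two known facts.
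\begin{enumerate}[(A)]
\item If $T$ and $\dv T$ are finite measures and $T$ is concentrated on a set of $\sigma$-finite $\HH^1$ measure, then $T$ is rectifiable \cite[Theorem 8.7]{ak00}.
\item If $T$ is rectifiable, $\|T\|+\MM(T)<\infty$, and $\dv T$ has finite support, then for every $\delta>0$ there is a polyhedral $G$ with $\dv G=\dv T$ and $\MM(G)\le\MM(T)+\delta$ \cite{cfm21}.
\end{enumerate}
Steps 4 and 5 below play the role of interior regularity for optimal networks \cite{xia04,bcm09}. We give a direct argument, since our sources and sinks need not be separated.

\begin{proof}
Suppose the statement is false. Then there are $h_n\to0$, minimizers, and normalized cells with $n\le N_n\le h_n^{-1/4}$ that have no refinement by cells of size at least $1/n$. Put $\eta_n=h_nN_n$ and $j_n=h_n\eta_n^{-3/2}D_n$. We pass to subsequences freely, and assume that $e_n/\eta_n\rightharpoonup\mu$ in $U_1$, where $\mu(U_1)\le1$.

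\medskip\noindent\emph{Step 1: the limit network.}
By \eqref{eq:vol}, $\dv j_n\to0$ in $L^1(U_1)$. Also $\|j_n\|_{L^2(U_1\setminus\Omega_n)}\le1/N_n\to0$. Applying \eqref{eq:flux} in subcubes, we see that $j_n$ is bounded in $L^1_{loc}(U_1)$. Its weak limit $T$ is divergence free and satisfies
\[
|T|(U_{r/2}(x))\le Cr^{-1/2}\mu(\overline U_r(x))^{3/2}\qquad\text{whenever }\overline U_r(x)\subset U_1 .
\]
For $|T|$-almost every $x$, differentiation of measures gives $\mu(B_{2r}(x))\le C_x|T|(B_{2r}(x))$ for small $r$. As for any Radon measure, we also have $|T|(B_{2r}(x))\le C|T|(B_{r/2}(x))$ along some sequence $r\to0$. Along this sequence the three inequalities give $|T|(B_{r/2}(x))\ge c_xr$. Hence $T$ is concentrated on a set of $\sigma$-finite $\HH^1$ measure. By (A), applied after a cutoff, $T=\theta\xi\HH^1$ is rectifiable.

\medskip\noindent\emph{Step 2: the lower bound}
\begin{align}\label{eq:lower}
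\mu\ge c_0\theta^{2/3}\HH^1 .
\end{align}
Take orthonormal coordinates $(x',z)$ and a cylinder $Z_r=\{|x'|<r,\ |z|<r\}\Subset U_1$. Let $\zeta=\zeta_1(x'/r)$, where $0\le\zeta_1\le1$ is a fixed cutoff in the unit disk with $\zeta_1(0)=1$. The functions $\Phi_n(z)=\int\zeta\,j_n\cdot e_z\,dx'$ satisfy
\[
\Phi_n'=\int(\nabla\zeta\cdot j_n+\zeta\dv j_n)\,dx' .
\]
They are thus bounded in $BV$ and converge in $L^1$ to a function $\Phi$, whose variation is at most $C|T|(Z_r)/r$. The functions $\Psi_n$ obtained by restricting the integral to $\Omega_n$ have the same limit in $L^1$.

On the disk at height $z$, let $p_n$ and $A_n$ be the perimeter and area of the slice of $\Omega_n$. Let $w_n=\int|D_n|^2/a_{\Omega_n}\,dx'$ and $\pi b_n^2=\int\zeta^2\chi_{\Omega_n}dx'$. The sharp planar Sobolev inequality for $\zeta\chi_{\Omega_n}$ gives $2\pi b_n\le p_n+CA_n/r$. The Cauchy--Schwarz inequality gives $\eta_n^3\Psi_n^2\le\pi b_n^2w_n$. By the arithmetic-geometric mean inequality,
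\[
c_0\eta_n|\Psi_n|^{2/3}\le2\pi b_n+w_n\le p_n+w_n+CA_n/r .
\]
Integrating in $z$ and using \eqref{eq:vol}, we get $c_0\int|\Phi|^{2/3}dz\le\mu(\overline Z_r)$.

Now center $Z_r$ at a point $x$ where $T$ has an approximate tangent line, with axis $\xi(x)$. As $r\to0$, the functions $\Phi(r\,\cdot)$ are bounded in $BV(-1,1)$ and converge weakly, hence in $L^1$, to $\theta(x)$. Thus $\liminf\mu(\overline Z_r)/(2r)\ge c_0\theta(x)^{2/3}$, and \eqref{eq:lower} follows by differentiation.

\medskip\noindent\emph{Step 3: the upper bound.}
For almost every $t\in(1/2,1)$ the cube $U=U_t$ has the following properties. By slicing, the flux of $T$ through $\partial U$ is a finite atomic measure
\[
g=-\dv(\chi_UT)=\sum_i\pm\theta_i\delta_{x_i},\qquad \theta_i=\theta(x_i),\qquad\theta_1\ge\theta_2\ge\dots
\]
Let $g_n$ be $j_n\cdot\nu$ minus its mean on $\partial U$. By Fatou's lemma and the divergence theorem, along a subsequence depending on $t$,
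\[
\int|g_n|\le C_t,\qquad g_n\rightharpoonup g,\qquad \eta_n^3\int g_n^2\to0,\qquad \HH^2(\Omega_n\cap\partial U)=o(\eta_n).
\]
We claim that
\begin{align}\label{eq:upper}
\mu(U)\le c_0\MM(T')+C\|g+\dv T'\|^{2/3}
\end{align}
for every $T'$ as in (B) whose divergence is supported on $\partial U$.

If a field $j$ vanishes outside $F\subset U$, call $P(F)/\eta_n+\eta_n^2\int|j|^2$ its \emph{cost}. The square root of the cost is subadditive under adding fields and taking unions of sets. By \eqref{eq:cut}, $\mu(U)$ is at most the lower limit of the costs of any divergence-free fields with fluxes $g_n$. By Lemma \ref{l:tree}, a datum $f$ of zero mean on a cube of side $\ell$ can be extended at cost at most
\begin{align}\label{eq:cost}
C\Big(\ell+\eta_n^3\int f^2\Big)\Big(\int|f|\Big)^{2/3}.
\end{align}

Let $G$ be polyhedral with divergence on $\partial U$. Assume first that $G$ lies in $U$ except for finitely many endpoints, each interior to a face and reached by a single segment normal to that face. Replace each segment of multiplicity $m$ by a cylinder of radius $\eta_n(m/\pi)^{2/3}$ carrying a uniform flux $m$. This costs $c_0m^{2/3}$ per unit length. At each interior vertex, join the cylinders by solving a Neumann problem in a ball of radius $O(\eta_n)$ that contains their ends and overlaps. By scaling, this costs $O(\eta_n)$. We obtain divergence-free fields of cost $c_0\MM(G)+o(1)$. Their fluxes $\tilde g_n$ converge weakly to $-\dv G$, with $\int|\tilde g_n|=\|\dv G\|$ and $\eta_n^3\int\tilde g_n^2\to0$.

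It remains to extend $f_n=g_n-\tilde g_n$. For small $\delta$, choose $O(\delta^{-2})$ cubes $U^i\subset U$ of side $\delta$ with bounded overlap, and a continuous partition of unity $\phi_i$ on $\partial U$ with $\operatorname{supp}\phi_i\subset\partial U^i$. Put $k_i=\int\phi_if_n/\int\phi_i$. Apply \eqref{eq:cost} to $\phi_i(f_n-k_i)$ in each $U^i$, and to $\sum k_i\phi_i$ in $U$. By H\"older's inequality, the total cost is at most
\[
C\delta^{1/3}\Big(\int|f_n|\Big)^{2/3}+C\Big(\sum_i\Big|\int\phi_if_n\Big|\Big)^{2/3}+o(1).
\]
Letting $n\to\infty$, we obtain
\[
\mu(U)^{1/2}\le(c_0\MM(G))^{1/2}+C\delta^{1/6}(C_t+\|\dv G\|)^{1/3}
+C\Big(\sum_i\Big|\int\phi_i\,d(g+\dv G)\Big|\Big)^{1/3}.
\]
This extends to a general $G$ by approximation. Indeed, project $G$ onto $\overline U$, which does not increase $\MM$, shrink it slightly, and join its endpoints to $\partial U$ by short normal segments. Letting $\delta\to0$ and using (B), we get
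\begin{align}\label{eq:root}
\mu(U)^{1/2}\le(c_0\MM(T'))^{1/2}+C\|g+\dv T'\|^{1/3}.
\end{align}

Finally, let $g'$ be a finitely supported measure on $\partial U$ with zero integral. Build the dyadic tree of Lemma \ref{l:tree} with segments in place of tubes, stop it at a generation that separates the atoms, and join its ends to the atoms. This gives a polyhedral $G'$ with $\dv G'=-g'-\dv T'$ and $\MM(G')\le C\|g'+\dv T'\|^{2/3}$. Applying \eqref{eq:root} to $T'+G'$ and letting $\|g'-g\|\to0$ proves \eqref{eq:upper}.

\medskip\noindent\emph{Step 4: absence of cycles.}
Decompose $\chi_UT$ as in \eqref{eq:smirnov}. Almost every arc is oriented by $\xi$ and joins two of the points $x_i$. Let $\mathcal A_k$ be the set of arcs with both ends among $x_1,\dots,x_k$, and let $T^k=\int_{\mathcal A_k}[\gamma]\,d\Pi$. Then
\begin{align}\label{eq:tail}
\|g+\dv T^k\|\le2\sum_{i>k}\theta_i .
\end{align}

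Suppose that $\psi$ is bounded and $Z=\int_{\mathcal A_k}\psi(\gamma)[\gamma]\,d\Pi$ is divergence free. Then $Z=z\chi_UT$ with $z$ bounded. For small $s>0$ and all $l\ge k$, the multiplicity of $T^l\pm sZ$ is at most $(1\pm sz)\theta$. Applying \eqref{eq:upper} to $T^l\pm sZ$, letting $l\to\infty$ and using \eqref{eq:lower}, we get
\[
\int_U\theta^{2/3}d\HH^1\le\int_U(1\pm sz)^{2/3}\theta^{2/3}d\HH^1 .
\]
Strict concavity forces $Z=0$.

Taking $\psi$ with zero mean on the arcs from $x_i$ to $x_j$, we see that almost all these arcs define the same current $[\gamma_{ij}]$. Next take $\psi$ constant on each such family of positive measure. This shows that every linear relation among the measures $\dv[\gamma_{ij}]$ also holds among the $[\gamma_{ij}]$. Those with $i,j\le k$ therefore span a space of dimension at most $k$. By Carath\'eodory's theorem for cones, \emph{$T^k$ is a positive combination of at most $k$ of these arcs.}

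\medskip\noindent\emph{Step 5: concentration on few arcs.}
For the rest of the proof, constants may depend on $T$, $t$ and $\alpha$. Suppose that $\sum\theta_i^\alpha<\infty$ for some $\alpha\in(0,2/3]$. Given $\lambda\in(0,1)$, let $k$ be the number of atoms with $\theta_i\ge\lambda$. Then $k\le C\lambda^{-\alpha}$ and $\sum_{i>k}\theta_i\le C\lambda^{1-\alpha}$.

Write $T^k$ as a positive combination of at most $k$ arcs, and drop the arcs whose coefficients are less than $\lambda$. Let $T'$ be what remains, and let $\Gamma_\lambda$ be the union of its arcs. By \eqref{eq:tail}, $\|g+\dv T'\|\le C\lambda^{1-\alpha}$. Since there is no cancellation, $\theta\ge\lambda$ almost everywhere on $\Gamma_\lambda$, and \eqref{eq:lower} gives $\mu(U\cap\Gamma_\lambda)\ge c_0\MM(T')$. Subtracting this from \eqref{eq:upper}, we obtain
\begin{align}\label{eq:conc}
\mu(U\setminus\Gamma_\lambda)\le C\lambda^{2(1-\alpha)/3}.
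\end{align}
By \eqref{eq:lower} again, $\HH^1(U\cap\{\lambda/2\le\theta<\lambda\})\le C\lambda^{-2\alpha/3}$. Summing over dyadic $\lambda$ gives $\int_U\theta^{3\alpha/4}d\HH^1<\infty$.

If $\theta^\alpha$ is locally $\HH^1$-integrable in $U_1$, then $\sum\theta_i^\alpha<\infty$ for almost every $t$, by the coarea formula. We have just shown that $\theta^{3\alpha/4}$ is then locally integrable as well. Starting from $\alpha=2/3$, we conclude that $\theta^\alpha$ is locally integrable for every $\alpha\in(0,2/3]$.

\medskip\noindent\emph{Step 6: conclusion.}
Fix $\alpha=\beta^2/9$ and an admissible $t>3/4$. For small $\tau$, take $\lambda=\tau^{9/\beta}$. Then $\Gamma_\lambda$ consists of at most $C\tau^{-\beta}$ arcs, and
\[
\HH^1(\Gamma_\lambda)\le\lambda^{-\alpha}\int_U\theta^\alpha d\HH^1\le C\tau^{-\beta},\qquad \mu(U\setminus\Gamma_\lambda)\le C\lambda^{1/3}=C\tau^{3/\beta}.
\]
Let $\{y_i^n\}$ be a maximal $\tau/2$-separated subset of $X_n\cap\overline U_{1/2}$ in the maximum norm. The cubes $U_\tau(y_i^n)$ are cells for large $n$, their cores cover this set, and there are at most $C\tau^{-3}$ of them. We may assume that their number is constant and that $y_i^n\to y_i$.

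At most $C\tau^{-1-\beta}$ of the cubes $\overline U_\tau(y_i)$ meet $\Gamma_\lambda$. Hence the total weight of these cells, divided by the weight of $U_1$, has upper limit at most
\[
\tau^{1+2\beta}\sum_i\mu(\overline U_\tau(y_i))^\beta\le C\tau^{1+2\beta}(\tau^{-1-\beta}+\tau^{-3}\tau^3)\le C\tau^\beta .
\]
For small fixed $\tau$ and large $n$ they form a refinement, which is a contradiction.
\end{proof}

\section{Branching at all scales}\label{s:branch}

Write $H=\HH^{3/2}_\infty$ for the Hausdorff content, that is, the infimum of $\sum(\operatorname{diam}A_i)^{3/2}$ over all countable covers. Since $v$ is harmonic outside $X$, Theorem \ref{t:holder} implies
\begin{align}\label{eq:remov}
\Big|\int v\,\Delta\phi\Big|\le Ch^{1/2}r^2\|\nabla^2\phi\|_{L^\infty}H(X\cap\operatorname{supp}\phi),\qquad\phi\in C_c^\infty(U_r(x)).
\end{align}
This is the estimate behind Carleson's removability theorem \cite{carleson63}, and we recall its proof. Cover a neighborhood of $X\cap\operatorname{supp}\phi$ by finitely many non-overlapping dyadic cubes with centers $z_i$ and sides $\ell_i\le Cr$. By \cite[Lemma 3.1]{hp70}, there are functions $\phi_i$ supported in the doubled cubes, with $|\nabla^k\phi_i|\le C\ell_i^{-k}$ for $k\le2$, whose sum equals $1$ on the union of the cubes. Then $\int v\Delta\phi=\sum_i\int(v-v(z_i))\Delta(\phi\phi_i)$. The $i$-th term is at most $Ch^{1/2}\ell_i^{3/2}r^2\|\nabla^2\phi\|_{L^\infty}$, and \eqref{eq:remov} follows.

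Let $M$ be as in Proposition \ref{p:thick}. Given $\sigma>0$, we call a cell $U_r(x)$ \emph{active} if
\[
N(x,r)\le M\qquad\text{and}\qquad H(X\cap\overline U_{3r/4}(x))\ge\sigma r^{3/2}.
\]

\begin{lemma}\label{l:inactive}
There are $\sigma,\tau_1>0$ such that, for small $h$, every cell with $N(x,r)\le h^{-1/4}$ is either active or has a refinement by cells of size at least $\tau_1r$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:thick}, it suffices to consider a normalized cell with $N\le M$ and $H(X\cap\overline U_{3/4})<\sigma$. The functions $h^{-1/2}(v-v(0))$ are uniformly bounded in $C^{1/2}(\overline U_1)$. By \eqref{eq:remov}, all their uniform limits as $\sigma\to0$ are harmonic in $U_{3/4}$. Hence, given any $\tau_1>0$, we can choose $\sigma$ so that
\[
\osc_{U_t(y)}v\le C_1h^{1/2}t\qquad\text{whenever }U_t(y)\subset U_{2/3}\text{ and }t\ge\tau_1,
\]
with $C_1$ independent of $\tau_1$.

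Fix $t_1\le1/100$ with $C_1t_1^{1/2}<\kappa(M)$. By Lemma \ref{l:nondeg}, every cell in $U_{2/3}$ with size in $[\tau_1,t_1]$ has $N>M$. It also has $N\le M\tau_1^{-2}\le h^{-1/4}$, so Proposition \ref{p:thick} applies to it.

Cover $X\cap\overline U_{1/2}$ by the cores of at most $Ct_1^{-3}$ cells of size $t_1$ centered in this set. Each weighs no more than $U_1$. Choose $k$ with $Ct_1^{-3}2^{-k}\le1/2$, and set $\tau_1=t_1\tau_0^k$. Refining all these cells $k$ times gives the required refinement.
\end{proof}

We fix this $\sigma$. The next lemma shows that active cells reproduce themselves.

\begin{lemma}\label{l:branch}
For every $\Lambda\ge1$ there is $\tau_2>0$ such that the following holds for small $h$. If a cell satisfies $N(x,r)\le\Lambda$ and $H(X\cap\overline U_{3r/4}(x))\ge r^{3/2}/\Lambda$, then it contains finitely many active cells with disjoint closures and with sizes $r_i\in[\tau_2r,r/2]$ such that
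\[
\sum_ir_i^d\ge r^d .
\]
\end{lemma}

\begin{proof}
Normalize the cell, and let $0<\delta'<\delta<1/100$ be chosen below. Cover $X'=X\cap\overline U_{3/4}$ by the cores of at most $C\delta^{-3}$ cells of size $\delta$ centered in $X'$. Their total weight is at most $C(\delta,\Lambda)$.

As long as the family contains an inactive cell of size greater than $\delta'$, replace it by the refinement from Lemma \ref{l:inactive}. All sizes stay at least $\tau_2=\tau_1\delta'$. Hence $N\le\Lambda\tau_2^{-2}\le h^{-1/4}$ throughout, and the lemma applies. The process terminates, the cores still cover $X'$, and the total weight has not increased.

By Lemma \ref{l:nondeg}, a cell of size $t$ weighs at least $ct^d$. The inactive cells in the final family have sizes at most $\delta'$, so their union has content at most $C(\delta,\Lambda)\delta'^{\,3/2-d}$. Choose $\delta'$ to make this less than $1/(2\Lambda)$. The active cells then cover a set of content at least $1/(2\Lambda)$. Vitali's lemma selects some of them, with disjoint closures, such that $\sum r_i^{3/2}\ge c/\Lambda$. Since $r_i\le\delta$,
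\[
\sum_ir_i^d\ge c\,\delta^{d-3/2}/\Lambda\ge1,
\]
provided that $\delta$ was chosen small in terms of $\Lambda$ and $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (i) is Proposition \ref{p:exist}. Let $(\Omega,D)$ be a minimizer for $R=\infty$ satisfying \eqref{eq:global}.

We first bound the energy far from the origin. Given $\lambda>0$, choose $t\in(\lambda L/2,\lambda L)$ with $\HH^2(\Omega\cap\partial B_t)\le C/(\lambda L)$. Since $1/L=h^{1/3}$,
\[
P(\Omega\cap B_t)+P(\Omega\setminus B_t)\le4\pi+C_\lambda h^{1/3}.
\]
Here $\delta=|\Omega\setminus B_t|=o(1)$. The isoperimetric inequality gives $P(\Omega\cap B_t)\ge4\pi-C\delta$ and $C\delta\le\frac12P(\Omega\setminus B_t)$. Together with \eqref{eq:global}, this yields
\[
e(\R^3\setminus B_{\lambda L})\le C_\lambda h^{1/3}=C_\lambda hL^2 .
\]
Thus every cube $U_r(x)$ disjoint from $B_{\lambda L}$ with $2\le r\le h^{-1/2}$ is thin and satisfies
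\begin{align}\label{eq:far}
N(x,r)\le C_\lambda(L/r)^2 .
\end{align}

Take $\lambda=1$ and let $r$ be a large multiple of $L$. By Lemma \ref{l:nondeg}, no such cube is centered in $X$. Hence $X\subset B_{CL}$. Now use \eqref{eq:remov} with a cutoff $\phi$ at scale $L$ that equals $1$ near $X$. Since $Q=\int\rho\phi=-\int v\Delta\phi$, we obtain
\[
H(X)\ge ch^{-1/2}=cL^{3/2}.
\]
In particular, $\operatorname{diam}X\ge cL$.

For a small fixed $\lambda$, we still have $H(X\setminus B_{2\lambda L})\ge cL^{3/2}$. Cover this set by the cores of boundedly many cubes of size $\lambda L/2$ centered in it. These cubes are cells. By \eqref{eq:far}, one of them satisfies the hypotheses of Lemma \ref{l:branch} with $\Lambda=\Lambda(Q,K)$. Therefore an active cell exists. Let $r_0$ be its size.

Starting from this cell, apply Lemma \ref{l:branch} repeatedly with $\Lambda=\max\{1,M,1/\sigma\}$. The smallness required of $h$ is the same at every step. We obtain nested generations of active cells, whose closures define a compact set $\mathcal C\subset X$.

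Give the first cell mass $r_0^d$, and divide the mass of each cell among its children in proportion to $r_i^d$. This defines a measure $\mathfrak m$ on $\mathcal C$, and by induction each cell of size $r$ has mass at most $r^d$. For $s<r_0$, consider the cells of size at most $s$ whose parents have size greater than $s$. Their closures are disjoint and cover $\mathcal C$, and their sizes are at least $\tau_2s$. A ball of radius $s$ meets boundedly many of them, so $\mathfrak m(B_s(y))\le C(\tau_2)s^d$ for all $y$. Hence $\HH^d(\mathcal C)>0$.

Every $x\in\mathcal C$ lies in arbitrarily small closed cubes, centered in $X$, in which $\Omega$ has volume fraction at most $C(Mh)^{3/2}<1/4$. If $x$ were not in $\Sigma$, then near $x$ the set $\Omega$ would either have full measure or be a $C^1$ subgraph. The lower limit of these fractions would then be at least $1/2$. Thus $\mathcal C\subset\Sigma$, and $\dim_H\Sigma\ge d$.

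Finally, for $R\ge CL$ the minimizer fits inside $B_R$. The confined and unconfined minimum values therefore agree, and every confined minimizer is an unconfined one. Conversely, every unconfined minimizer is, after a translation, a confined one. So $\dim_H\Sigma<2$ by Theorem \ref{t:known}.
\end{proof}

\section{Discussion}

Thin tentacles are responsible for the ill-posedness of the conducting drop model \cite{mn16}. In the regularized model they have a positive cost, which restores existence. For large $\eps$, however, this cost is small enough that tentacles are present in the ground state, and they branch without end. Fractal singular sets are known for stable minimal hypersurfaces in specially constructed metrics \cite{simon23}. Here they occur for every global minimizer of a homogeneous and isotropic energy in $\R^3$, without boundary data or external fields.

Theorem \ref{t:main} also limits what the regularity theory can achieve. No upper bound on $\dim_H\Sigma$ that holds for all $\eps$ can be smaller than $3/2$, and the threshold $Q_0(\eps,K)$ in Theorem \ref{t:known} must tend to zero as $\eps\to\infty$. In addition, non-spherical minimizers exist without confinement, in line with an expectation stated in \cite{mv23}.

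Some care is needed in the physical interpretation. We keep $K$ fixed, so the Debye radius $(\eps K)^{1/2}$ is large and the flux in the filaments is carried by polarization. The constant $\eps_0$ comes from compactness arguments, and we make no claim about a particular liquid such as water. The results concern global minimizers, so they do not exclude Taylor cones as metastable or transient shapes. In a real liquid the cascade would also be cut off at molecular scales.

Two questions remain open. The first is whether $\dim_H\Sigma$ tends to $3/2$ as $\eps\to\infty$. We have proved only the lower bound, and induced charges of both signs might produce more branches than the count in Section 2 suggests. The second is whether there is an intermediate range of $\eps$ in which minimizers have only conical singularities.

\end{document}
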